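\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\DD}{D}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Inc}{Inc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\sI{{\mathcal I}}
\newcommand\sM{{\mathcal M}}
\newcommand\sN{{\mathcal N}}
\newcommand\sO{{\mathcal O}}
\newcommand\hO{\widehat{\mathcal O}}
\newcommand\PP{{\mathbb P}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\mm{{\mathfrak m}}
\newcommand\ee{\varepsilon}
\newcommand\oA{{\bar A}}

\begin{document}
\title{Singularities of the Hilbert scheme of space curves\\ on smooth surfaces}
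\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace*{-0.5in}

\begin{abstract}
\noindent We show that every singularity defined over $\overline\QQ$ occurs on the Hilbert scheme $\HH(d,g)_{sc}$ of smooth connected curves in $\PP^3$ once suitable equations for it have been squared. More precisely, up to a smooth factor it has equations $f_1,\dots,f_N$, each with non-zero linear term, such that $k[[t]]/(f_1^2,\dots,f_N^2)$ is a completed local ring of $\HH(d,g)_{sc}$. The original singularity, nilpotents included, can be recovered from this ring. It follows that the loci in $\HH(d,g)_{sc}$ defined by the dimension of the tangent space satisfy Murphy's law as schemes. We also prove Murphy's law, with no squaring, for the Hilbert-flag scheme of smooth connected curves on smooth surfaces in $\PP^3$.
\end{abstract}

\section{Introduction and Main Results}

The subject of this paper is the local structure of the Hilbert scheme $\HH(d,g)_{sc}$ of smooth connected curves of degree $d$ and genus $g$ in $\PP^3$. Mumford \cite{Mu} discovered that it can be non-reduced along a whole component. Many more such components have since been found on surfaces of low degree, see e.g.\ \cite{K1,N,KO,K2}, and Dan \cite{D2} obtained others from non-reduced Noether--Lefschetz loci. These examples raise the question of how complicated the scheme structure of $\HH(d,g)_{sc}$ can be.

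For smooth curves in projective spaces of unbounded dimension, Vakil \cite{V} proved that \emph{Murphy's law} holds: up to a smooth factor, every singularity defined over the integers occurs. His construction gives no information about $\PP^3$. There the curves studied by Kleppe and Ottem \cite{KO} behave quite regularly. They lie on a smooth surface of degree $s$, the Hilbert-flag scheme $\DD(d,g;s)$ is smooth at them, and non-reducedness is tied to the non-vanishing of $H^1(\sI_C(s))$. We prove that for large $s$ the singularities of both schemes are as varied as singularities in general.

Throughout, $k$ is algebraically closed of characteristic zero. By a \emph{singularity defined over $\overline\QQ$} we mean a ring $B=\hO_{Z_k,z}$, where $Z$ is a scheme of finite type over $\QQ$ and $z\in Z(k)$. Schemes over number fields are of finite type over $\QQ$, so they are included, and $Z$ need not be reduced. In Section 5 we prove:

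\begin{theorem}\label{main}
Let $B$ be a singularity defined over $\overline\QQ$. For every sufficiently large $s$ there is a smooth connected curve $C$ of degree $d>s^2$ on a smooth surface of degree $s$ in $\PP^3$, with
\[H^1(\sI_C(s))=H^1(\sI_C(s-4))=0,\]
which has the following property. Put $h=h^0(\sN_C)$ and $P=k[[t_1,\dots,t_h]]$. There are $f_1,\dots,f_N\in\mm_P\smallsetminus\mm_P^2$ such that

\smallskip
{\rm I)} \ $\hO_{\HH(d,g)_{sc},(C)}\simeq P/(f_1^2,\dots,f_N^2)$, and

\smallskip
{\rm II)} $P/(f_1,\dots,f_N)$ is a power series ring over $B$.
\end{theorem}

No information is lost in the squaring, because the partial derivatives of the $f_i^2$ generate the ideal $(f_1,\dots,f_N)$. To express this intrinsically, let $\HH(d,g)^{(h)}_{sc}$ be the closed subscheme of $\HH(d,g)_{sc}$ defined by the $(h-1)$-st Fitting ideal of the sheaf of differentials. Its points are the curves with $h^0(\sN_C)\ge h$.

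\begin{corollary}\label{cormain}
Let $B$, $C$ and $h$ be as in Theorem~\ref{main}.

{\rm (i)} The completed local ring of $\HH(d,g)^{(h)}_{sc}$ at $(C)$ is a power series ring over $B$. Thus the schemes $\HH(d,g)^{(h)}_{sc}$ satisfy Murphy's law in characteristic zero.

{\rm (ii)} Up to smooth factors, the singularity of $\HH(d,g)_{sc}$ at $(C)$ determines $B$.

{\rm (iii)} The completed local ring of $(\HH(d,g)_{sc})_{red}$ at $(C)$ is a power series ring over $B_{red}$.
\end{corollary}

For example, if $B$ is Artinian, then $(C)$ lies on a single irreducible component, and $B$ can be read off from the nilpotent structure of that component. A classification of the non-reduced structures on components of $\HH(d,g)_{sc}$ would therefore contain a classification of all finite local $\overline\QQ$-algebras.

We do not prove that $B$ itself occurs on $\HH(d,g)_{sc}$, so Murphy's law in its literal form is not settled here for that scheme. For the Hilbert-flag scheme we obtain it in Section 6:

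\begin{theorem}\label{flag}
Let $B$ be a singularity defined over $\overline\QQ$. For every sufficiently large $s$ there is a smooth connected curve $C$ on a smooth surface $S\subset\PP^3$ of degree $s$ such that $\hO_{\DD(d,g;s),(C,S)}$ is a power series ring over $B$.
\end{theorem}

Theorem~\ref{main} comes from an exact computation of a class of local rings. A \emph{stick figure} is a union $\Gamma=L_1\cup\dots\cup L_r$ of distinct lines in $\PP^3$, no three of which have a point in common. Its \emph{incidence scheme} $\Inc(\Gamma)$ is the closed subscheme of ${\mathbb G}(1,3)^r$ given by one Pl\"ucker equation for each node $L_i\cap L_j$, saying that the $i$-th and $j$-th lines meet. A \emph{weighting} of $\Gamma$ is a choice of positive integers $n_i$ such that $n_i\ne n_j$ whenever $L_i\cap L_j$ is a node. In Section 4 we prove:

\begin{theorem}\label{local}
Let $\Gamma$ be a weighted stick figure with $r$ lines and $N$ nodes. Let $S$ be a general surface of degree $s\ge 2r+2$ containing $\Gamma$, and put $E=\sum n_iL_i$. Then the completed local ring of the relative Picard scheme at $(\sO_S(E),S)$ has the form
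\[P/(f_1^2,\dots,f_N^2),\qquad f_i\in\mm_P\smallsetminus\mm_P^2,\]
where $P$ is a power series ring over $k$ and $P/(f_1,\dots,f_N)$ is a power series ring over $\hO_{\Inc(\Gamma),\Gamma}$. The same holds for the completed local ring of $\HH(d,g)_{sc}$ at a smooth curve $C\equiv E+nH$, where $H$ is a hyperplane section and $n\gg0$.
\end{theorem}

The closest earlier work concerns Noether--Lefschetz loci. Maclean \cite{Ma} used a second-order invariant to show that the quintics containing two coplanar lines support a non-reduced such locus, and combinations of curves with unequal coefficients were studied further by Dan \cite{D1} and Movasati \cite{Mo}. The passage from these loci to $\HH(d,g)_{sc}$ is that of \cite{KO} and \cite{D2}. Theorem~\ref{local} supplies the complete equations, and does so even when $\Inc(\Gamma)$ is singular. To show that $\Inc(\Gamma)$ can be arbitrary we adapt the method of von Staudt and Mn\"ev \cite{Mn} to lines in space. Normal fields with poles, which appear in Sections 4 and 6, were used to compute obstructions by Mukai and Nasu \cite{MN}. For Hilbert schemes of points, forms of Murphy's law were proved for strata by Erman \cite{Er} and up to retraction by Jelisiejew \cite{Je}.

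\subsection{Notations and terminology}

We write $\sI_X$ and $\sN_X$ for the ideal sheaf and the normal sheaf of $X\subset\PP^3$, and $\sN_{X/S}$ for the normal sheaf in a surface $S$. Linear equivalence is denoted by $\equiv$. A power series ring has finitely many variables, possibly none. The letter $A$ denotes an Artin local $k$-algebra with residue field $k$, and $A\to\oA$ is always a \emph{small extension}, that is, a surjection whose kernel $(\ee)$ has length one. Lifts and deformations of subschemes are flat. Connecting homomorphisms are represented by \v Cech cocycles $\sigma_\alpha-\sigma_\beta$, where the $\sigma_\alpha$ are local lifts.

\section{Background}

\subsection{The Hilbert-flag scheme and the relative Picard scheme}

The scheme $\DD(d,g;s)$ parameterizes pairs $C\subset S$ consisting of a curve of degree $d$ and genus $g$ and a surface of degree $s$ in $\PP^3$. Let $\Pic$ be the relative Picard scheme of the family of smooth surfaces of degree $s$. Near a pair with $S$ smooth there are morphisms
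\[\HH(d,g)\xleftarrow{\ pr_1\ }\DD(d,g;s)\xrightarrow{\ \pi\ }\Pic,\qquad \pi(C,S)=(\sO_S(C),S).\]
We use two facts from \cite[Sect.~2]{KO}. If $H^1(\sI_C(s))=0$, then $pr_1$ is smooth at $(C,S)$, and it is \'etale there if $C$ is also integral of degree $d>s^2$. If $H^1(\sO_S(C))=0$, then $\pi$ is smooth at $(C,S)$.

For a divisor $E$ on $S$ put $R=\hO_{\Pic,(\sO_S(E),S)}$. Since $H^1(\sO_S)=0$, a local homomorphism $R\to A$ is the same as a deformation $S_A\subset\PP^3_A$ of $S$ to which $\sO_S(E)$ lifts, and the lift is unique up to isomorphism.

\begin{lemma}\label{toHilb}
For $n\gg0$ the system $|E+nH|$ contains smooth connected curves. Any such curve $C$ satisfies $d>s^2$ and $H^1(\sI_C(s))=H^1(\sI_C(s-4))=0$, and $\hO_{\HH(d,g)_{sc},(C)}$ is a power series ring over $R$.
\end{lemma}

\begin{proof}
The two groups are dual to $H^1(\sO_S(C-4H))$ and $H^1(\sO_S(C))$, so they vanish for $n\gg0$. Twisting by $\sO(n)$ is an automorphism of $\Pic$. Now use Bertini's theorem and the facts above.
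\end{proof}

\subsection{Lifting Cartier divisors}

Let $E$ be an effective divisor on a smooth surface $S$. Let $S_A$ be a deformation of $S$, and let $E_\oA\subset S_\oA$ be a lift of $E$. Two local equations $g,g'$ on $S_A$ of lifts of $E_\oA$ satisfy $g'=\text{unit}\cdot(g+\ee a)$, and we put
\[[g':g]=a/g\ \in\ \sO_S(E)/\sO_S=\sN_{E/S}.\]
This symbol is additive, and it vanishes exactly when the two lifts agree. If we choose such equations $g_\alpha$ on an affine cover, we get a cocycle
\begin{equation}\label{gamma}
\gamma_{\alpha\beta}=[g_\alpha:g_\beta].
\end{equation}
Write $g_\alpha/g_\beta=e_{\alpha\beta}(1+\ee\tilde\gamma_{\alpha\beta})$ with $e_{\alpha\beta}$ a unit and $\tilde\gamma_{\alpha\beta}$ a section of $\sO_S(E)$. Taking coboundaries shows that the image of $[\gamma]$ under $H^1(\sN_{E/S})\to H^2(\sO_S)$ is, up to sign, the obstruction to lifting $\sO(E_\oA)$ to $S_A$, cf.\ \cite{Bl}.

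For local equations of lifts of a curve on $S$ we have
\begin{equation}\label{root}
[w'^{\,n}:w^n]=n\,[w':w].
\end{equation}
As $k$ has characteristic zero, induction on the length of $A$ shows that $w$ and $w'$ define the same divisor if $w^n$ and $w'^{\,n}$ do.

\subsection{Stick figures}

Let $\Gamma=L_1\cup\dots\cup L_r$ be a weighted stick figure. When we write a node as $p=L_i\cap L_j$, we always take $n_i>n_j$. For each node we fix affine coordinates $x,y,z$ centred at $p$ with
\[L_i=\{y=z=0\},\qquad L_j=\{x=z=0\}.\]
We write $x_p,y_p$ when the node has to be specified.

\begin{lemma}\label{stick}
{\rm (i)} $H^1(\sI_\Gamma(v))=0$ for $v\ge r-1$, and a general surface of degree $s\ge r$ containing $\Gamma$ is smooth.

{\rm (ii)} For each node $p$ and each $v\ge 2r-2$ there is a form $\Pi_p\in H^0(\sI_\Gamma(v))$ which has order $2$ at $p$, with a non-zero coefficient of $xy$, and order at least $3$ at all other nodes.
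\end{lemma}

\begin{proof}
(i) The ideal of a union of $r$ linear subspaces is $r$-regular \cite{DS}. This gives the vanishing and shows that $\sI_\Gamma(s)$ is globally generated. By Bertini's theorem a general member is smooth outside $\Gamma$. Being singular imposes two conditions at a given smooth point of $\Gamma$ and one condition at a node, so a general member is smooth along $\Gamma$ as well.

(ii) Let $h_l$ be the equation of a general plane through $L_l$. For $p=L_i\cap L_j$, multiply $h_ih_j\prod_{l\ne i,j}h_l^2$ by a power of a linear form which vanishes at no node.
\end{proof}

Consider lifts $L_{i,A},L_{j,A}\subset\PP^3_A$ of the two lines through a node. After a change of coordinates they are $\{y=z=0\}$ and $\{x=a+by,\ z=c+ey\}$ with $a,b,c,e\in\mm_A$. Their intersection is $\Spec A/(c)$, and the Pl\"ucker equation is $c=0$. When it holds, a further linear change turns the lines into two coordinate axes. Hence for an $A$-point of $\Inc(\Gamma)$ lifting $\Gamma$, and any exponents $m_i$, the ideal $\bigcap\sI_{L_{i,A}}^{m_i}$ defines a locally trivial family. In particular,
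\begin{equation}\label{liftforms}
H^0\Big(\bigcap\sI_{L_{i,A}}^{m_i}(v)\Big)\to H^0\Big(\bigcap\sI_{L_{i,\oA}}^{m_i}(v)\Big)\ \text{ is onto if }\ H^1\Big(\bigcap\sI_{L_i}^{m_i}(v)\Big)=0.
\end{equation}

Let $S\supset\Gamma$ be smooth of degree $s\ge2r+2$. Denote by $\mathcal F(A)$ the set of deformations $S_A\subset\PP^3_A$ which contain a lift of every $L_i$. These lifts are unique, because $\sN_{L_i/S}\simeq\sO_{\PP^1}(2-s)$ has no sections.

\begin{lemma}\label{F}
The functor $\mathcal F$ is smooth, of relative dimension $h^0(\sI_\Gamma(s))-1$, over the local functor of $\Inc(\Gamma)$ at $\Gamma$.
\end{lemma}

\begin{proof}
The lifts of the two lines through a node are transversal divisors on $S_A$. They therefore meet along a section, and so they satisfy the Pl\"ucker equation. Smoothness is \eqref{liftforms} with all $m_i=1$ and $v=s$.
\end{proof}

\section{A criterion for lifting a weighted sum of lines}

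In this section $\Gamma$ is a weighted stick figure with $r$ lines and $N$ nodes, $S=\{F=0\}$ is any smooth surface of degree $s\ge2r+2$ containing $\Gamma$, and $E=\sum n_iL_i$. The sheaf $\sO_S(E)$ may lift to a deformation of $S$ although the lines do not. We will see that the discrepancy is measured by one element of square zero for each node.

Near a node $p=L_i\cap L_j$, the functions $y$ and $x$ cut out $L_i$ and $L_j$ on $S$. Put $\sM=\sO_S(\Gamma)/\sO_S$ and $\sM_0=\bigoplus_i\sO_S(L_i)/\sO_S=\bigoplus_i\sN_{L_i/S}$. There is an exact sequence
\[0\to\sM_0\to\sM\to\bigoplus_pk\to0,\qquad a/(xy)\mapsto a(p).\]
We have $H^0(\sM)=0$, since $\Gamma\cdot L_i\le 2-s+r-1<0$ for all $i$. Moreover $H^1(\sM)\to H^2(\sO_S)$ is injective, since $H^1(\sO_S(\Gamma))\simeq H^1(\sI_\Gamma(s-4))^\vee=0$. Hence the sequence
\begin{equation}\label{basic}
0\longrightarrow k^N\xrightarrow{\ \partial\ }H^1(\sM_0)\longrightarrow H^2(\sO_S)
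\end{equation}
is exact. Let $\delta_i:H^0(\sO_{L_i}(s))\to H^1(\sN_{L_i/S})$ be the connecting map of
\[0\to\sN_{L_i/S}\to\sN_{L_i}\xrightarrow{\,dF\,}\sO_{L_i}(s)\to0,\]
and define
\[\alpha_E:H^0(\sO_S(s))\to H^1(\sM_0),\qquad \alpha_E(G)=\sum_i n_i\,\delta_i(G|_{L_i}).\]

Fix a finite cover of $S$ by sets $U_\alpha$, cut out by affine open subsets of $\PP^3$, of three kinds. Those of the first kind miss $\Gamma$. Those of the second kind meet only one line $L_i$, which has an equation $w_\alpha$ on $U_\alpha$. Finally, for each node $p=L_i\cap L_j$ there is one set $U_p$ containing $p$; it meets only $L_i$ and $L_j$, and these have the equations $y$ and $x$ on $U_p$. No node lies in two sets of the cover.

\begin{definition}
An \emph{admissible system} on a deformation $S_A$ consists of lifts of all the functions $w_\alpha,x_p,y_p$, denoted by the same letters, and of \emph{parameters} $u_p\in\mm_A$ with $u_p^2=0$, such that the functions
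\begin{equation}\label{eqns}
g_\alpha=1,\qquad g_\alpha=w_\alpha^{n_i},\qquad g_p=x^{n_j-1}y^{n_i-1}(xy-u_p)
\end{equation}
on the three kinds of open sets are the local equations of a Cartier divisor $E_A$.
\end{definition}

Near $(L_i\cap U_p)\smallsetminus\{p\}$ put $w_p=y-u_p/(n_ix)$. As soon as $u_p^3=0$, the binomial formula gives
\begin{equation}\label{binom}
g_p=x^{n_j}\Big(w_p^{n_i}-\frac{n_i-1}{2n_i}\,u_p^2\,x^{-2}y^{n_i-2}\Big).
\end{equation}
The symmetric formula holds along $L_j$, with $w_p=x-u_p/(n_jy)$. For an admissible system the last term vanishes. By the remark after \eqref{root}, the functions $w_\alpha$ and $w_p$ then define lifts $\Lambda_i$ of the lines $L_i$ with the nodes removed, and $E_A=\sum n_i\Lambda_i$ away from the nodes. If all $u_p$ are zero, they define lifts of the whole lines.

\begin{lemma}\label{key}
Let $S_A=\{F_A=0\}$ be a deformation of $S$, and let an admissible system on $S_\oA$ be given. Choose arbitrary lifts to $A$ of its functions and parameters. Define $g_\alpha$ by \eqref{eqns} and $\gamma$ by \eqref{gamma}.

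{\rm (i)} If $\sO(E_\oA)$ lifts to $S_A$, then $u_p^2=0$ in $A$ for every node $p$.

\noindent Suppose from now on that $u_p^2=0$ in $A$ for every $p$.

{\rm (ii)} The cocycle $\gamma$ has values in $\sM_0$. If $[\gamma]=\partial c$ with $c\in k^N$, then the system lifts to an admissible system on $S_A$ with parameters $u_p+\ee c_p$.

{\rm (iii)} Choose the lifted functions on open subsets of $\PP^3_A$. Then replacing $F_A$ by $F_A+\ee G$ changes $[\gamma]\in H^1(\sM_0)$ by $\alpha_E(G)$.

{\rm (iv)} Two admissible systems on $S_A$ which lift the given one have the same parameters.
\end{lemma}

\begin{proof}
(i) Write $u_p^2=\ee b_p$ with $b_p\in k$; then $u_p^3=0$. Let $\theta_p$ be the section of $\sO_S(2\Gamma)/\sO_S$ over $U_p\smallsetminus\{p\}$ which equals
\[-\frac{n_i-1}{2n_i}\cdot\frac{b_p}{x^2y^2}\ \text{ along }L_i,\qquad -\frac{n_j-1}{2n_j}\cdot\frac{b_p}{x^2y^2}\ \text{ along }L_j .\]
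Put $\theta_\alpha=0$ on the other sets of the cover. By \eqref{binom} and \eqref{root}, along any line $L_l$ we have
\begin{equation}\label{split}
\gamma_{\alpha\beta}=(\theta_\alpha-\theta_\beta)+n_l\,[w_\alpha:w_\beta],
\end{equation}
and the last term has at most a simple pole along $L_l$.

Let $\omega\in H^0(\omega_S(-\Gamma))$. Multiplication by $\omega$ gives a commutative diagram
\[\begin{array}{ccccccccc}
0&\to&\sO_S&\to&\sO_S(2\Gamma)&\to&\sO_S(2\Gamma)/\sO_S&\to&0\\
&&\downarrow&&\downarrow&&\downarrow&&\\
0&\to&\omega_S&\to&\omega_S(\Gamma)&\to&\omega_\Gamma&\to&0
\end{array}\]
whose right vertical map kills the last term of \eqref{split}. By assumption $[\gamma]$ maps to zero in $H^2(\sO_S)$. So the class of $\omega\theta_\alpha-\omega\theta_\beta$ lies in the kernel of the trace $H^1(\omega_\Gamma)\to H^2(\omega_S)=k$. Up to sign, the trace of this class is the sum of the residues of the $\omega\theta_p$ on the two branches at each node $p$.

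Write $\omega=\varphi_p\,xy\,dx\wedge dy$ near $p$. The local generator $dx\wedge dy/(xy)$ of $\omega_\Gamma$ has residue $1$ on one branch and $-1$ on the other. We obtain
\begin{equation}\label{residue}
\sum_{p=L_i\cap L_j}\Big(\frac1{n_i}-\frac1{n_j}\Big)\,b_p\,\varphi_p(p)=0 .
\end{equation}
Now fix $p$, and let $\omega$ correspond to the form $\Pi_p$ of degree $s-4\ge2r-2$ under $\omega_S\simeq\sO_S(s-4)$. On $S$ the coordinate $z$ vanishes to order at least $2$ at $p$, so $\varphi_p(p)\ne0$. At the other nodes $\varphi_q(q)=0$. Since $n_i\ne n_j$, we get $b_p=0$.

(ii) All $\theta_\alpha$ now vanish, so $\gamma$ has values in $\sM_0$ by \eqref{split}. Replacing $w_\alpha$ by $w_\alpha+\ee a$ changes $g_\alpha$ by the symbol $n_ia/w_\alpha$. Replacing $(x,y,u_p)$ by $(x+\ee a,\,y+\ee b,\,u_p+\ee c_p)$ changes $g_p$ by the symbol
\begin{equation}\label{change}
\frac{n_ja}{x}+\frac{n_ib}{y}-\frac{c_p}{xy}.
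\end{equation}
Every section of $\sM$ over a set of the cover arises in this way. If $[\gamma]=\partial c$, then $\gamma_{\alpha\beta}=\sigma_\alpha-\sigma_\beta$ for sections $\sigma_\alpha$ of $\sM$ with $\sigma_p\equiv c_p/(xy)$ modulo $\sM_0$. Changing each $g_\alpha$ by $-\sigma_\alpha$ makes the local divisors agree, and the parameters become $u_p+\ee c_p$.

(iii) Near a point of $L_l\cap U_\alpha\cap U_\beta$ we can write $w_\alpha=ew_\beta+bF_A+\ee a$ with $e$ a unit. The new surface replaces $a$ by $a-bG$, so $[w_\alpha:w_\beta]$ changes by $-bG/w_\alpha$. This depends only on the reductions modulo $\mm_A$. Let $v_\alpha$ be the local section of $\sN_{L_l}$ with $dF(v_\alpha)=G$ and $dw_\alpha(v_\alpha)=0$. Then $dw_\alpha(v_\alpha-v_\beta)=-bG$, so the change is the cocycle $v_\alpha-v_\beta$, which represents $\delta_l(G|_{L_l})$. Now use \eqref{split}.

(iv) The symbols comparing the two systems are sections of $\sM$, and they agree on overlaps. They vanish because $H^0(\sM)=0$, and then \eqref{change} shows that the parameters are equal.
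\end{proof}

\begin{proposition}\label{param}
Let $R=\hO_{\Pic,(\sO_S(E),S)}$. There are elements $u_p\in\mm_R$ with $u_p^2=0$, one for each node, with the following properties.

{\rm (i)} For each local homomorphism $R\to A$, the surface $S_A$ carries an admissible system, compatible with base change, whose parameters are the images of the $u_p$.

{\rm (ii)} The ring $R/(u_p)_p$ pro-represents $\mathcal F$. In particular it is a power series ring over $\hO_{\Inc(\Gamma),\Gamma}$.
\end{proposition}

\begin{proof}
Let $R\to A$ be given, together with an admissible system on $S_\oA$. The sheaf $\sO(E_\oA)$ is the unique lift of $\sO_S(E)$, so it lifts to $S_A$. By Lemma~\ref{key}(i) the lifted parameters have square zero, and $[\gamma]\in\im\partial$ by \eqref{basic}. So the system lifts by Lemma~\ref{key}(ii). Applying this to a chain of small extensions through the rings $R/\mm_R^n$ and passing to the limit gives the $u_p$ and proves (i).

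If all $u_p$ map to zero in $A$, we have seen that the lines lift. Conversely let $S_A\in\mathcal F(A)$. Then $\sO_S(E)$ lifts, so we have a map $R\to A$. By induction the $u_p$ vanish in $\oA$, and the system on $S_\oA$ consists of local equations of the unique lifts $L_{i,\oA}$. Lift these to local equations of the $L_{i,A}$. This gives an admissible system on $S_A$ with zero parameters, so the $u_p$ vanish in $A$ by Lemma~\ref{key}(iv). The last assertion is Lemma~\ref{F}.
\end{proof}

\section{Local rings of $\HH(d,g)_{sc}$}

We keep the notation of Section 3. To prove Theorem~\ref{local} we must show that there are no relations other than $u_p^2=0$. This is where we need $S$ to be general.

\begin{lemma}\label{general}
Let $S$ be a general surface of degree $s\ge 2r+2$ containing $\Gamma$. Then

{\rm (i)} $\im\alpha_E+\im\partial=H^1(\sM_0)$;

{\rm (ii)} for each node $p$ there is a $c\in k^N$ with $c_p\neq0$ and $\partial c\in\im\alpha_E$.
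\end{lemma}

\begin{proof}
At a node $p=L_i\cap L_j$ write $F=zF_1+xyF_2$. Here $F_1(p)\ne0$, as $S$ is smooth. Put
\[\tau_p=\Big(\frac1{n_i}-\frac1{n_j}\Big)\frac{F_2(p)}{F_1(p)}.\]
Adding to $F$ a multiple of the form $\Pi_p$ of degree $s$ changes $\tau_p$ arbitrarily and does not affect the other $\tau_q$. So we may assume that $\tau\in k^N$ is general.

On $V=\bigoplus_lH^0(\sO_{L_l}(s))$ consider the maps
\[\Delta=\sum n_l\delta_l:V\to H^1(\sM_0),\qquad \mu:V\to k^N,\quad \mu((G_l))_p=\frac{G_i(p)-G_j(p)}{F_1(p)}.\]
The map $\Delta$ is onto, since $H^1(\sN_{L_l})=0$. The kernel of $\mu$ is $H^0(\sO_\Gamma(s))$, so $\Delta(\ker\mu)=\im\alpha_E$ by Lemma~\ref{stick}(i).

For $c\in k^N$ choose rational sections $\nu_l(c)$ of $\sN_{L_l}$, regular away from the nodes, whose principal parts at $p=L_i\cap L_j$ are
\[\frac{c_p}{n_ix}\,\partial_y\ \text{ on }L_i,\qquad \frac{c_p}{n_jy}\,\partial_x\ \text{ on }L_j.\]
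This is possible because $H^1(\sN_{L_l})=0$. We make the choice linear in $c$ and independent of $F$. On $L_i$ we have $dF(\partial_y)=xF_2$, and on $L_j$ we have $dF(\partial_x)=yF_2$. So $G(c)=(dF(\nu_l(c)))_l$ has no poles and lies in $V$. Near $p$, the section $\nu_i(c)$ differs by a regular section from the section $c_p/(n_ixy)$ of $\sN_{L_i/S}$, and similarly on $L_j$. It follows that
\[\Delta(G(c))=-\partial c,\qquad \mu(G(c))=({\rm diag}(\tau)+M)\,c.\]
Here $(Mc)_p$ is the difference of the $\partial_z$-components of $\nu_i(c)$ and $\nu_j(c)$ at $p$. The matrix $M$ does not depend on $F$, so ${\rm diag}(\tau)+M$ is invertible.

Given $G'\in V$, put $c=({\rm diag}(\tau)+M)^{-1}\mu(G')$. Then $G'-G(c)\in\ker\mu$, and hence
\begin{equation}\label{solve}
\Delta(G')+\partial c\in\im\alpha_E .
\end{equation}
This proves (i). For (ii), choose $v\in H^0(\sN_{L_i})$ with a non-zero $\partial_z$-component at $p$. Let $G'$ be $dF(v)$ on $L_i$ and zero on the other lines. Then $\Delta(G')=0$, and $b=\mu(G')$ is a vector independent of $F$ with $b_p\neq0$. By Cramer's rule the numerator of $c_p$ is a polynomial in $\tau$ with leading term $b_p\prod_{q\ne p}\tau_q$. So $c_p\ne0$, and \eqref{solve} gives (ii).
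\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Write $R=P/I$, where $P$ is a power series ring over $k$ and $I\subset\mm_P^2$. Let $f_p\in\mm_P$ be a lift of the element $u_p$ of Proposition~\ref{param}. The ideal $J$ generated by the $f_p^2$ is contained in $I$.

Suppose that $J\ne I$. By Nakayama's lemma there is an ideal $I'$ with $J+\mm_PI\subset I'\subset I$ and $I/I'$ of length one. By the Artin--Rees lemma,
\[A=P/(I'+\mm_P^n)\longrightarrow\oA=P/(I+\mm_P^n)\]
is a small extension for large $n$. The parameters of the admissible system on $S_\oA$ lift to the elements $f_p\in A$, which have square zero. Choose any lift $S_A$ of the surface. By Lemmas~\ref{key}(iii) and \ref{general}(i) we can change it so that $[\gamma]\in\im\partial$. Then $E_\oA$ lifts by Lemma~\ref{key}(ii), and so $R\to\oA$ lifts to a map $R\to A$. The composite $P\to R\to A$ and the quotient map $P\to A$ agree modulo $\ee$. Hence they agree on $\mm_P^2$, which contains $I$. So $I$ maps to zero in $A$, a contradiction. Therefore $I=J$.

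It follows that $P/(f_p)_p=R/(u_p)_p$, which is a power series ring over $\hO_{\Inc(\Gamma),\Gamma}$ by Proposition~\ref{param}(ii).

Next fix $p$, and use Lemma~\ref{general}(ii) to choose $G$ and $c$ with $\alpha_E(G)=\partial c$ and $c_p\neq0$. Over $k[\ee]$ the trivial deformation has $\gamma=0$. By Lemma~\ref{key}(ii) and (iii), the surface $F+\ee G=0$ carries an admissible system with parameters $\ee c$. This surface defines a map $R\to k[\ee]$, and $u_p$ maps to $\ee c_p\neq0$ by Lemma~\ref{key}(iv). Thus $f_p\notin\mm_P^2$.

The statement on $\HH(d,g)_{sc}$ now follows from Lemma~\ref{toHilb}.
\end{proof}

Before turning to singular incidence schemes, we record what the theorem says in the simplest case.

\begin{corollary}\label{forest}
In Theorem~\ref{local}, suppose that the dual graph of $\Gamma$ has no cycles. Then $(C)$ lies on a unique irreducible component $W$ of $\HH(d,g)_{sc}$, and
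\[\hO_{\HH(d,g)_{sc},(C)}\simeq k[[t_1,\dots,t_h]]/(t_1^2,\dots,t_N^2).\]
So $W$ has multiplicity $2^N$. Moreover
\[\dim W=(4-s)d+g+\binom{s+3}3+\binom{s-1}3-2-r(s-3).\]
\end{corollary}

\begin{proof}
Adding the lines one at a time, we see that $\Inc(\Gamma)$ is smooth of dimension $4r-N$ at $\Gamma$. The map $\mu$ above is onto, so $h^0(\sO_\Gamma(s))=r(s+1)-N$. By Lemma~\ref{F}, the ring $R/(u_p)_p$ is therefore regular of dimension $\binom{s+3}3-1-r(s-3)$.

By Lemma~\ref{key} and \eqref{basic}, the tangent space of $R$ is $\alpha_E^{-1}(\im\partial)$. Since $h^1(\sM_0)=r(s-3)$, Lemma~\ref{general}(i) shows that its dimension is $\dim R/(u_p)_p+N$. So the $f_p$ are part of a regular system of parameters. To get $\dim W$, add $\dim|C|=(4-s)d+g-1+\binom{s-1}3$.
\end{proof}

\begin{remark}
For $r=1$ this is the dimension found in \cite{KO} for curves on a surface containing a line. Two meeting lines give components of multiplicity two with $H^1(\sI_C(s))=0$ for every $s\ge6$. If two meeting lines had the same weight, their node would drop out of \eqref{residue}. This reflects the fact that the two lines can be smoothed to a conic.
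\end{remark}

\section{Arbitrary singularities and the proof of Theorem~\ref{main}}

The usual plane configurations of points and lines are of no use here, since a stick figure has no triple points. We encode numbers by the lines of one ruling of a quadric instead.

Consider finitely many distinct points of $\PP^1$. A \emph{cross-ratio relation} $(o,o';a,b;a',b')$ between six of them is the equation saying that $(o,o',a,b)$ and $(o,o',a',b')$ have the same cross-ratio. In a coordinate with $o=0$ and $o'=\infty$ it reads $ab'=a'b$.

\begin{lemma}\label{points}
Let $B$ be a singularity defined over $\overline\QQ$. There is a scheme $X$ of configurations of distinct labelled points of $\PP^1$, defined by finitely many cross-ratio relations, which has a completed local ring that is a power series ring over $B$.
\end{lemma}

\begin{proof}
Let $B=\hO_{Z_k,z}$, with $Z\subset{\mathbb A}^m$ defined by polynomials with integer coefficients in $z_1,\dots,z_m$. Adjoin an invertible variable $t$, and use $t$ and $x_i=z_i+t$ as coordinates. After multiplying by $t$, moving terms and adding $t$ to both sides, each equation says that two non-zero polynomials with non-negative integer coefficients and no constant term are equal.

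Build these polynomials from $t$ and the $x_i$ by additions and multiplications, with a new variable for each intermediate result. On $\{z\}\times{\mathbb A}^1$ every such result is a polynomial in $t$ of positive degree, because its leading coefficient is a positive integer. So for general $t$ none of them takes the value $0$ or $1$. Replace each addition $v''=v+v'$ by the equations $wv''=v$, $w'v''=v'$ and $w+w'=1$, with new variables $w$ and $w'$. These also avoid $0$ and $1$. We may therefore assume that $Z$ is defined by equations of the forms
\begin{equation}\label{normal}
v_1v_2=v_3,\qquad v_1+v_2=1,\qquad v_1=v_2,
\end{equation}
and that no coordinate of $z$ is $0$ or $1$. By introducing copies of variables we may also assume that no variable occurs twice in one equation.

One of our points will be called $\infty$. The relations are invariant under ${\rm PGL}_2$, so up to a smooth factor we may keep this point at infinity. For finite points put $\rho(a,b,c)=(c-a)/(b-a)$. To each variable $v$ attach a cluster of three points $a,b,c$, and identify $v$ with $\rho(a,b,c)$. To each equation \eqref{normal} attach a further cluster, of four points in the first case and of three in the others, subject to the respective conditions
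\begin{align*}
&\rho(a,b,c)=v_1,\quad \rho(a,c,e)=v_2,\quad \rho(a,b,e)=v_3;\\
&\rho(a,b,c)=v_1,\quad \rho(b,a,c)=v_2;\\
&\rho(a,b,c)=v_1,\quad \rho(a,b,c)=v_2.
\end{align*}
In every cluster the first two points are free, and the others are determined by them and by the variables. What remains of the conditions is exactly \eqref{normal}. We choose the free points general. Since no variable is $0$ or $1$, all the points are then distinct.

Each condition has the form $\rho(a,b,c)=\rho(a',b',c')$ for two triples in different clusters. Introduce a new point $o$, and replace the condition by the two relations
\[(o,\infty;a,b;a',b'),\qquad (o,\infty;a,c;a',c').\]
The first is a linear equation for $o$ with invertible leading coefficient $(b'-a')-(b-a)$. It says that $o$ is the fixed point of the affine map taking $a,b$ to $a',b'$. The second then says that this map takes $c$ to $c'$, which is the original condition. The point $o$ depends only on the two clusters, and it moves when either of them is translated. As two clusters are linked by at most one condition, the new points are distinct from each other and from the old ones.
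\end{proof}

\begin{proposition}\label{univ}
For every singularity $B$ defined over $\overline\QQ$ there is a stick figure $\Gamma$ such that $\hO_{\Inc(\Gamma),\Gamma}$ is a power series ring over $B$.
\end{proposition}

\begin{proof}
Take $X$ and its point from Lemma~\ref{points}. Write $\PP^3=\PP(U\oplus U)$ with $\dim U=2$. For $a\in\PP^1$ let $\ell_a$ be the graph of $a\cdot{\rm id}_U$, where $\ell_\infty=\PP(0\oplus U)$. These lines form one ruling of a smooth quadric $Q$. The figure $\Gamma$ will consist of the following lines:
\begin{itemize}
\item three lines $m_1,m_2,m_3$ of the other ruling;
\item a line $\ell_a$ for each point $a$ of the configuration, required to meet $m_1,m_2,m_3$;
\item five lines $e_1,e_2,e_3,\lambda,\lambda'$ for each relation $(o,o';a,b;a',b')$. Each $e_i$ is required to meet $\ell_o,\ell_{o'},\lambda$ and $\lambda'$. Moreover $\lambda$ is required to meet $\ell_a$ and $\ell_b$, and $\lambda'$ to meet $\ell_{a'}$ and $\ell_{b'}$.
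\end{itemize}

We first solve these incidence equations over an Artin ring. The group ${\rm PGL}_4$ is transitive on triples of pairwise skew lines, so up to a smooth factor we may fix the $m_i$. The scheme of lines meeting all three is a smooth conic in ${\mathbb G}(1,3)$, namely $\{\ell_a\}\simeq\PP^1$.

Consider one relation, in a coordinate with $o=0$ and $o'=\infty$. Take $\lambda$ and $\lambda'$ to be the graphs of endomorphisms $\phi$ and $\phi'$ of $U$. The incidences of $\lambda$ with $\ell_a$ and $\ell_b$ read $\det(\phi-a)=\det(\phi-b)=0$. Since $a-b$ is a unit, $\phi$ is diagonalizable with eigenvalues $a$ and $b$, and its two eigenlines are free parameters. In particular $\phi$ is invertible.

The scheme of lines meeting $\ell_0$ and $\ell_\infty$ is $\ell_0\times\ell_\infty$. So $e_i$ is spanned by vectors $(v_i,0)$ and $(0,v_i')$, and its incidence with $\lambda$ reads $\phi v_i\wedge v_i'=0$. Thus $e_i$ is determined by the free parameter $[v_i]\in\PP(U)$. We take the three points $[v_i]$ distinct.

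The incidences of $\lambda'$ with the $e_i$ say that $\phi^{-1}\phi'$ preserves each $[v_i]$, that is, $\phi'=c\phi$ for a scalar $c$. The last two incidences are
\[(ca-a')(cb-a')=0,\qquad (ca-b')(cb-b')=0.\]
At the closed point we take $c=a'/a=b'/b$. Then $cb-a'$ and $ca-b'$ are units, and the two equations are equivalent to $c=a'/a$ and $ab'=a'b$. Hence the five lines impose exactly the given relation and contribute five free parameters. The completed local ring of the scheme defined by all the prescribed incidences is therefore a power series ring over that of $X$.

It remains to check that for general parameters there are no further incidences and no triple points. The $e_i$ belonging to one relation are pairwise skew. So are $\lambda$ and $\lambda'$, because $c\ne1$. Each of the five lines, taken by itself, is a general line joining the two skew lines of the first ruling that it is required to meet. Such a line misses any given third line. So it misses the $m_i$, the other lines $\ell_a$, and the lines of the other relations, whose parameters are independent. Finally, the graph of prescribed incidences contains no triangle, since the six points of a relation are distinct. So no three lines have a point in common.
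\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\Gamma$ from Proposition~\ref{univ}, with any weighting. For instance, give weight $1$ to the $\ell_a$, weight $2$ to the $m_i$ and $e_i$, and weight $3$ to the lines $\lambda,\lambda'$. For $s\ge2r+2$, Theorem~\ref{local} and Lemma~\ref{toHilb} give the curve $C$ and the $f_i$. The number of variables is $h^0(\sN_C)$, because all $f_i^2$ lie in $\mm_P^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cormain}]
The completed module of differentials at $(C)$ is generated by $dt_1,\dots,dt_h$, with the relations $2f_i\,df_i=0$. Its $(h-1)$-st Fitting ideal is generated by the entries $2f_i\,\partial f_i/\partial t_j$ of this presentation. Each $f_i$ has a partial derivative which is a unit, so this ideal is $(f_1,\dots,f_N)$. This proves (i). The construction depends only on the completed local ring, since $h$ is its embedding dimension, and it commutes with adjoining power series variables. This proves (ii). Part (iii) holds because the $f_i$ are nilpotent in the local ring.
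\end{proof}

\section{Singularities of $\DD(d,g;s)$}

In this section we prove Theorem~\ref{flag}. We now take $C\equiv nH-E$ with $n$ small compared to $s$, and show that a lift of $C$ forces all the parameters $u_p$ to vanish.

Let $\Gamma$ be a weighted stick figure with $r$ lines, and let $\Phi\subset\PP^3$ be the scheme with ideal $\bigcap\sI_{L_i}^{n_i}$. Fix $n>\sum n_i$ with $H^1(\sI_\Phi(n))=0$. Let $S=\{F=0\}$ be a smooth surface containing $\Gamma$, of degree
\[s\ge\max\{2r+2,\ n+r\}.\]

\begin{lemma}\label{order}
Let $L$ be a line of $\Gamma$ and let $\Sigma$ be the divisor of nodes on $L$. For every $v\ge0$ the restriction map
\[H^0\big(\Sym^v\sN_L^\vee(n)(\Sigma)\big)\longrightarrow H^0\big((\sN_{L/S}^\vee)^{\otimes v}(n)(\Sigma)\big)\]
is injective.
\end{lemma}

\begin{proof}
This is clear for $v=0$. For $v\ge1$ the kernel of the map of sheaves is $\Sym^{v-1}\sN_L^\vee(n-s)(\Sigma)$. It is a sum of line bundles of degree at most $n-s+r-1<0$.
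\end{proof}

In particular, a form of degree $n$ has the same order along $L$ in $\PP^3$ as on $S$. Hence $H^0(\sI_\Phi(n))\simeq H^0(\sO_S(nH-E))$. The divisor
\[nH-E=\sum n_i(H-L_i)+\Big(n-\sum n_i\Big)H\]
is very ample, since each $|H-L_i|$ is base-point free. So a general $T\in H^0(\sI_\Phi(n))$ cuts out $E+C$ on $S$, with $C$ smooth and connected.

For a node $p=L_i\cap L_j$, let $T_{n_i}$ be the part of $T$ of degree $n_i$ in $y,z$. For general $T$ we have
\begin{equation}\label{open}
\partial_yT_{n_i}\big|_{x=0}\ne0\quad\text{in }k[y,z].
\end{equation}
Indeed this is an open condition. With the planes $h_l$ from the proof of Lemma~\ref{stick}, it holds for the product of $z^{n_j}h_i^{n_i-n_j}\prod_{l\ne i,j}h_l^{n_l}$ and a form not vanishing at $p$, because $n_i>n_j$.

\begin{proposition}\label{flagprop}
For such a curve $C$, the ring $\hO_{\DD(d,g;s),(C,S)}$ is a power series ring over $\hO_{\Inc(\Gamma),\Gamma}$.
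\end{proposition}

\begin{proof}
Let $C_A\subset S_A$ be a deformation of the pair. Then $\sO_{S_A}(n)(-C_A)$ lifts $\sO_S(E)$. Proposition~\ref{param} gives an admissible system on $S_A$, with parameters $u_p$ and divisor $E_A$. The divisor $C_A+E_A$ is cut out by a form $T_A$ of degree $n$ which lifts $T$. We claim that
\begin{equation}\label{claim}
\text{all }u_p\text{ vanish, and }\ T_A\in H^0\Big(\bigcap\sI_{L_{i,A}}^{n_i}(n)\Big),
\end{equation}
where the $L_{i,A}\subset S_A$ are the resulting lifts of the lines. By induction we may assume \eqref{claim} over $\oA$, and write $u_p=\ee c_p$ with $c_p\in k$.

Let $L=L_i=\{y=z=0\}$ be one of the lines, and put $m=n_i$. Lift $L_\oA$ to a line in $\PP^3_A$. After a linear change of coordinates which is trivial modulo $\mm_A$, this line is $\{y=z=0\}$. Away from $\Sigma$, the curve $\Lambda_i\subset S_A$ of Section 3 is another lift of $L_\oA$. So it has equations
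\[y=\ee\nu_1,\qquad z=\ee\nu_2,\]
where $\nu=\nu_1\partial_y+\nu_2\partial_z$ is a section of $\sN_L$ over $L\smallsetminus\Sigma$. The formulas for $w_p$ show that $\nu$ has at most simple poles on $\Sigma$. At a node $p=L_i\cap L_j$ its principal part is $c_p\partial_y/(mx)$.

By the induction hypothesis $T_A=T^0+\ee T'$, where $T^0\in(y,z)^m$ and $T'$ is a form over $k$. Work in the local ring at the generic point of $L$, and let $\sigma$ be the automorphism $(y,z)\mapsto(y+\ee\nu_1,z+\ee\nu_2)$. Then
\[\sigma(T_A)=T^0+\ee\Theta,\qquad \Theta=T'+\nu_1\partial_yT+\nu_2\partial_zT .\]
The automorphism $\sigma$ takes the ideal of the divisor $m\Lambda_i$ to $(y,z)^m+(\sigma F_A)$. Since $T_A$ vanishes on $m\Lambda_i$, this ideal contains $\ee\Theta$. As $m\Lambda_i$ is flat over $A$, we get $\Theta\in(y,z)^m+(F)$.

The part $\Theta_v$ of degree $v$ in $y,z$ is a global section of $\Sym^v\sN_L^\vee(n)(\Sigma)$. If the lowest non-zero part had degree $v<m$, it would restrict to zero on $\sN_{L/S}$, contrary to Lemma~\ref{order}. Hence $\Theta\in(y,z)^m$. In particular
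\[\nu_1\partial_yT_m+\nu_2\partial_zT_m=-T'_{m-1}\]
has no poles. By \eqref{open} it follows that $c_p=0$ at every node where $L$ is the line of larger weight. Letting $L$ vary, we find that all $u_p$ vanish.

Now $\Lambda_i$ extends to a line $L_{i,A}\subset S_A$. We repeat the argument with this line as the chosen lift. Then $\nu=0$ and $T'=\Theta\in(y,z)^m$. This proves \eqref{claim}.

Thus forgetting the curve maps the deformation functor of $(C,S)$ to $\mathcal F$. This map is smooth. Indeed, let $S_A\in\mathcal F(A)$ and $C_\oA\subset S_\oA$ be given. By \eqref{claim} and \eqref{liftforms}, the form $T_\oA$ lifts to a form $T_A$ in $\bigcap\sI_{L_{i,A}}^{n_i}$. Its divisor on $S_A$, minus $\sum n_iL_{i,A}$, is a lift of $C_\oA$. We conclude by Lemma~\ref{F}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flag}]
Apply Proposition~\ref{flagprop} to the stick figure of Proposition~\ref{univ}.
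\end{proof}

\begin{remark}
The curves of Theorem~\ref{flag} also lie on the singular surface $T=0$, of degree $n<s$. We make no claim that $pr_1$ is smooth at these pairs, so Theorem~\ref{flag} does not remove the squares from Theorem~\ref{main}.
\end{remark}

\end{document}
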